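\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\dphi}{\partial_\phi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

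\title[Smooth solutions which follow $s$-point vortices]{Smooth solutions of the generalized SQG equations which follow $s$-point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the generalized surface quasi-geostrophic (SQG) equation associated with the fractional Laplacian of any order $s\in(0,1)$, in any open subset of the plane. We prove that its point vortex system, in which the boundary acts through the fractional Robin function, is a limit of smooth solutions. For any number of vortices, any signs and any smooth monotone profiles, suitably prepared vortices of size $\eps$ remain smooth, keep their shape and obey the point vortex equations up to $O(\eps^2)$. This lasts longer than every power of $1/\eps$, unless the vortices approach one another or the boundary. No assumption on the lifespan is needed, and the SQG equation and the more singular models are included. We also construct smooth solutions, global forward in time, which converge to any given self-similarly expanding configuration. Both results follow from the polynomial stability of an almost invariant family of vortices.
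\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The generalized surface quasi-geostrophic equations govern a scalar carried by a planar flow, whose stream function is recovered from the scalar through a fractional Laplace equation. Let $s\in(0,1)$ and let $\Omega\subset\R^2$ be open. The Green function of $(-\Delta)^s$ in $\Omega$, with zero exterior condition, has the form
$$
G_\Omega(x,y)=F(x-y)-H_\Omega(x,y),\qquad F(x)=c_s|x|^{2s-2},\qquad c_s=\frac{\Gamma(1-s)}{4^s\pi\Gamma(s)},
$$
where $H_\Omega$ is smooth in $\Omega\times\Omega$, and vanishes if $\Omega=\R^2$. The fractional Robin function is $\cR_\Omega(x)=H_\Omega(x,x)$. With $\nabla^\perp=(\partial_2,-\partial_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$, the equation is
\begin{equation}\label{gsqg}
\partial_t\theta+\{\psi,\theta\}=0,\qquad \psi(t,x)=\int_\Omega G_\Omega(x,y)\theta(t,y)\,dy .
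\end{equation}
The case $s=1/2$ is the SQG equation \cite{CMT}, and the limit $s\to1$ corresponds to the Euler equation. For $s<1/2$ the velocity is less regular than $\theta$.

By a smooth solution we mean a $C^\infty$ solution whose support stays in a compact subset of $\Omega$ on compact time intervals. Such solutions exist locally in time and are unique, see \cite{CCCGW} and Lemma \ref{lem-local}. We write $B_r$ for the open disc of radius $r$ centered at $0$.

\subsection{Derivation of the $s$-point vortex system}

For $Z=(z_1,\dots,z_N)\in\R^{2N}$ we set
$$
d(Z)=\min\Big\{\min_{j\neq k}|z_j-z_k|,\ \min_j\dist(z_j,\R^2\setminus\Omega)\Big\},
$$
leaving aside the trivial case of one vortex in the plane. Given strengths $\gamma_j\neq0$, the $s$-point vortex system is the equation $\dot Z=V^0(Z)$ on $\{d>0\}$, where
\begin{equation}\label{pv}
V_j^0=\frac1{\gamma_j}\nabla^\perp_{z_j}\cH,\qquad 
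\cH(Z)=\sum_{j<k}\gamma_j\gamma_kG_\Omega(z_j,z_k)-\frac12\sum_j\gamma_j^2\,\cR_\Omega(z_j).
\end{equation}
Djitte and Sueur \cite[Section 1.4]{DS} discuss this system, relate the stability of a single vortex to the critical points of $\cR_\Omega$, and mention its rigorous derivation from \eqref{gsqg} as an open problem.

Let us first recall what is known for the Euler equation. The derivation is due to Turkington \cite{Turk} for one vortex in a domain and to Marchioro and Pulvirenti \cite{MP} in general. D\'avila, del Pino, Musso and Wei \cite{DPMW} constructed smooth solutions with a precise profile along any collision-free trajectory on a fixed time interval. For general separated configurations of almost circular vortices, Meyer \cite{Meyer} proved confinement up to times of order $\eps^{-1}|\log\eps|^{-1/2}$, where $\eps$ is the size of the vortices. See also \cite{CW} for a global persistence result in bounded domains.

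For $s<1$ and $\Omega=\R^2$, Geldhauser and Romito \cite{GR} treated weak solutions when $2s>\sqrt3$. Rosenzweig \cite{Ros} treated $s>1/2$ and vortices of one sign, assuming that the smooth solutions exist on a time interval independent of $\eps$. Further localization results are in \cite{CGM13,CGM}. The lifespan is a real difficulty: a vortex of size $\eps$ turns over in a time of order $\eps^{4-2s}$, and the local theory gives no more than that. Concentrated smooth solutions are known near rigidly moving configurations, see for instance \cite{ADPMW,CQZZ}. We know of no earlier result, for any $s<1$, which provides smooth solutions along a general trajectory.

Throughout the paper we fix \emph{profiles} $\Theta_1,\dots,\Theta_N$. These are radial functions in $C_c^\infty(B_1)$ such that $\int\Theta_j=\gamma_j$ and $\sigma_j\Theta_j$ is a nonincreasing function of the radius, where $\sigma_j$ is the sign of $\gamma_j$. All constants may depend on $s$, $N$ and the profiles.

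\begin{thm}\label{thm-main}
Let $s\in(0,1)$, let $\Omega\subset\R^2$ be open and let $d(Z_0)>\delta>0$. For $0<\eps<\delta/20$ there is $\theta_0^\eps\in C_c^\infty(\Omega)$, the image of $\sum_j\eps^{-2}\Theta_j((\cdot-z_{0,j})/\eps)$ under an area-preserving diffeomorphism, with the following property.

For all integers $M\geq1$ and $m\geq5$ there are $\eps_0,C>0$, independent of $\Omega$ and $Z_0$, such that for $\eps\leq\eps_0$ the solution of \eqref{gsqg} with initial datum $\theta_0^\eps$ is smooth on an interval $[0,T_\eps]$, on which
\begin{equation}\label{shape}
\theta(t,x)=\sum_{j=1}^N\frac1{\eps^2}\,\theta_j\Big(t,\frac{x-z_j(t)}\eps\Big),\qquad \supp\theta_j(t)\subset B_2,\qquad \|\theta_j(t)-\Theta_j\|_{H^m}\leq C\eps^{4-2s}.
\end{equation}
Here $Z$ is a smooth curve with $Z(0)=Z_0$, $d(Z(t))\geq\delta$ and
\begin{equation}\label{motion}
|\dot Z(t)-V^0(Z(t))|+|\cH(Z(t))-\cH(Z_0)|\leq C\eps^2 .
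\end{equation}
Moreover, either $T_\eps=\eps^{-M}$ or $d(Z(T_\eps))=\delta$.
\end{thm}

The second alternative can be excluded in the following situations, in each of which $\delta$ is chosen small enough.

\begin{cor}\label{cor}
Let $s\in(0,1)$ and let $\theta$, $Z$, $T_\eps$ be as in Theorem \ref{thm-main}, with $\eps$ small.
\begin{itemize}
\item[(i)] Let $Z^0:[0,T]\to\{d>0\}$ be any solution of the $s$-point vortex system and let $Z_0=Z^0(0)$. Then $\theta$ is smooth on $[0,T]$, and $|Z-Z^0|\leq C\eps^2$ on $[0,T]$. In particular $\theta(t)\rightharpoonup\sum_j\gamma_j\delta_{z_j^0(t)}$ as $\eps\to0$.
\item[(ii)] If $\Omega=\R^2$ and all the $\gamma_j$ have the same sign, then $T_\eps=\eps^{-M}$.
\item[(iii)] If $N=1$ and $\Omega$ is bounded and Lipschitz, then $T_\eps=\eps^{-M}$, and $\cR_\Omega(z_1(t))$ is constant up to $O(\eps^2)$.
\item[(iv)] Let $Z_*$ be a strict local extremum of $\cH$ (of $\cR_\Omega$, if $N=1$). For every $r>0$ there is $r'>0$ such that $|Z_0-Z_*|<r'$ implies $T_\eps=\eps^{-M}$ and $|Z-Z_*|<r$ on $[0,\eps^{-M}]$.
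\end{itemize}
\end{cor}

\begin{remark}
Let us make the scope of these statements precise.
\begin{itemize}
\item As in \cite{DPMW}, the data are prepared: they are not exactly radial near each $z_{0,j}$. They do not depend on $M$ or $m$. By Theorem \ref{thm-stab} below, they may be perturbed in $H^m$, near the cores, by a high enough power of $\eps$. We claim nothing for arbitrary concentrated data.
\item The system \eqref{pv} may be chaotic, so one cannot expect $Z$ to stay near one fixed trajectory beyond times of order $|\log\eps|$. This is why \eqref{motion} is a statement on the equation satisfied by $Z$.
\end{itemize}
\end{remark}

\subsection{Global smooth solutions}

Let $\Omega=\R^2$, identified with $\C$. The nonradial global smooth solutions of the SQG equation which we know of move rigidly \cite{CCG,GS,ADPMW,CQZZ} or converge to a single unstable vortex \cite{CFMS}. For the Euler equation, solutions which follow an expanding configuration of three vortices were obtained by Zbarsky \cite{Zb} and by D\'avila, del Pino, Musso and Parmeshwar \cite{DPMP}. There, global existence is known beforehand. For $s<1$ it is part of the problem.

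\begin{thm}\label{thm-global}
Let $s\in(0,1)$ and $\kappa=1/(4-2s)$. Let $Z^0(t)=t^\lambda\widehat Z$, $t>0$, be a solution of the $s$-point vortex system in the plane, with $\lambda\in\C$, $\operatorname{Re}\lambda=\kappa$ and $d(\widehat Z)>0$. Then there are $t_0>0$ and a smooth solution of \eqref{gsqg} on $[t_0,\infty)$ of the form
$$
\theta(t,x)=\sum_{j=1}^N\theta_j(t,x-z_j^0(t)),\qquad\supp\theta_j(t)\subset B_2,
$$
such that $\|\theta_j(t)-\Theta_j\|_{H^m}\leq C_m\,t^{-\kappa/2}$ for every $m$.
\end{thm}

\begin{remark}
Self-similar motions of three vortices are well known, see for instance \cite{BB}, and they exist for every $s$. Indeed, let $l_j$ be the side of the triangle $\widehat Z$ opposite to the $j$-th vortex. Then \eqref{pv} gives
$$\frac{d}{dt}l_3^2=c\,\mathcal A\,\gamma_3\,(l_2^{2s-4}-l_1^{2s-4})$$
and its cyclic permutations, where $\mathcal A$ is the signed area and $c\neq0$ depends only on $s$. For any nondegenerate scalene triangle we can therefore choose the $\gamma_j$ so that $\dot l_j=\kappa l_j$ for all $j$ at $\widehat Z$. Then $V^0(\widehat Z)$ is an infinitesimal similarity, and after a translation $V^0(\widehat Z)=\lambda\widehat Z$ with $\operatorname{Re}\lambda=\kappa$. By homogeneity, $t^\lambda\widehat Z$ is a solution.
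\end{remark}

\subsection{An almost invariant family and its stability}\label{sec-family}

By scaling, it is equivalent to consider vortices of unit size which are far apart. A function of $Z\in\{d>20\}$ and $y\in B_4$, which may also depend on $\Omega$, is said to be $O(d^{-k})$ if it and \emph{each of its derivatives in $(Z,y)$} is bounded by $Cd(Z)^{-k}$, with constants independent of $\Omega$.

Let $R_\alpha$ be the rotation of angle $\alpha$ and let $\dphi=y_1\partial_2-y_2\partial_1$. We denote by $\overline h$ the average of $h\circ R_\alpha$ over $\alpha$, and we set $\Pi h=h-\overline h$. Products, brackets and compositions of $N$-tuples of functions are taken componentwise, and $\langle f,g\rangle=\sum_j\int_{B_4}f_jg_j$.

By \emph{charts} we mean smooth maps $X_j(Z,y)=z_j+\Phi_j(Z,y)$, where each $\Phi_j(Z,\cdot)$ is an area-preserving diffeomorphism of $\R^2$ equal to the identity outside $B_4$. For an $N$-tuple $\vartheta$ supported in $B_4$ we set
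$$
\cX_Z\vartheta=\sum_j\vartheta_j\circ X_j(Z,\cdot)^{-1},\qquad 
(K\vartheta)_j(y)=\sum_k\int G_\Omega\big(X_j(Z,y),X_k(Z,y')\big)\vartheta_k(y')\,dy'.
$$
The operator $K=K(Z)$ is symmetric, and $K\vartheta$ is the stream function of $\cX_Z\vartheta$ read in the charts. Let $\partial_a$, $1\leq a\leq2N$, denote the derivatives in $Z$. The field $(\nabla_yX_j)^{-1}\partial_aX_j$ is divergence free, so it equals $\nabla^\perp P_{a,j}$ for a unique $P_{a,j}(Z,\cdot)$ vanishing at $0$. For any function $g$,
\begin{equation}\label{defP}
\partial_a(g\circ X_j)=\{P_{a,j},g\circ X_j\}.
\end{equation}
We write $P_U=\sum_aU_aP_a$ for $U\in\R^{2N}$. Brackets are invariant under the charts. Hence $\theta(t)=\cX_{Z(t)}\vartheta(t)$ solves \eqref{gsqg} if and only if
\begin{equation}\label{chart-eq}
\partial_t\vartheta+\{K\vartheta-P_{\dot Z},\vartheta\}=0 .
\end{equation}
If $K\Theta-P_V$ were radial for some vector field $V(Z)$, each solution of $\dot Z=V(Z)$ would thus give an exact solution $\cX_{Z(t)}\Theta$. This can be achieved up to an error of infinite order.

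\begin{thm}\label{thm-family}
There are charts and a vector field $V$ on $\{d>20\}$ such that
$$
\Phi_j^{\pm1}=\id+O(d^{2s-4}),\qquad V=V^0+O(d^{2s-5}),
$$
and such that $\cS=K\Theta-P_V$ satisfies $\Pi\cS=O(d^{-n})$ on $B_3$ for every $n$.
\end{thm}

The central result of the paper is that, near this family, perturbations grow at most polynomially in time, however the centers move.

\begin{thm}\label{thm-stab}
Consider the charts and the field $V$ of Theorem \ref{thm-family}. For every integer $m\geq5$ there is $p\geq1$, and for every $n\in\N$ there is $D_{m,n}$, both independent of $\Omega$, such that the following holds. Let
$$
d(Z_0)>D\geq D_{m,n},\qquad T\geq2,\qquad D^{-n}\leq\eta\leq T^{-3p},\qquad 1\leq r\leq2 .
$$
Let $f_0$ be smooth, supported in $\overline{B_r}$, with $\|f_0\|_{H^m}\leq\eta$. Then there are $T'\in(0,T]$ and a smooth curve $Z:[0,T']\to\{d\geq D\}$, with $Z(0)=Z_0$, such that the solution of \eqref{gsqg} with initial datum $\cX_{Z_0}(\Theta+f_0)$ is smooth on $[0,T']$ and equals $\cX_{Z(t)}(\Theta+f(t))$, where
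\begin{equation}\label{stab}
\|f(t)\|_{H^m}+|\dot Z(t)-V(Z(t))|\leq T^p\eta,\qquad\supp f(t)\subset\overline{B_{r+T^p\eta}} .
\end{equation}
Either $T'=T$ or $d(Z(T'))=D$. The same statement holds backward in time.
\end{thm}

The proof combines two estimates. The first is in a negative Sobolev norm and is allowed to lose derivatives. The second variation of the energy at the radial vortices is definite modulo translations, but it is not conserved when the centers move. We use its definiteness to build, by a normal form, a weaker quadratic quantity which is conserved to all orders. The second estimate is in $H^m$. In coordinates which follow the differential rotation of each vortex, the nonlocal term contributes only at lower order, for every $s>0$, and is absorbed by interpolation with the first estimate.

Several ingredients come from earlier work. The definiteness is Arnold's stability mechanism, studied for planar vortices by Gallay and \v Sver\'ak \cite{GSv}. Expansions for deformed vortices appear in \cite{Gallay,DPMW}. Theorem \ref{thm-family} follows the idea of Hamiltonian slow manifolds \cite{MacKay}, and the normal form is in the spirit of adiabatic theory \cite{Nenciu}. The choice of $Z(t)$ comes from modulation theory \cite{Wein}, the cancellation in the $H^m$ estimate from \cite{CCCGW}, and the backward construction in Theorem \ref{thm-global} from the theory of multi-solitons \cite{Merle}.

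\subsection{Organization of the rest of the paper}

Sections \ref{sec2} and \ref{sec3} contain the proofs of Theorems \ref{thm-family} and \ref{thm-stab}. We deduce Theorem \ref{thm-main} and Corollary \ref{cor} in Section \ref{sec4}, and Theorem \ref{thm-global} in Section \ref{sec5}. The appendix contains the estimates on the Green function, an energy inequality and the local theory.

\section{Proof of Theorem \ref{thm-family}}\label{sec2}

We give the argument in Section \ref{sec21}. It rests on three lemmas, which are proved afterwards.

\subsection{Scheme of the proof}\label{sec21}

If $g$ is smooth and radial, then $\nabla g=-wy$ and $\{g,\cdot\}=w\dphi$, where
\begin{equation}\label{radial}
w(y)=-\int_0^1\tau\,(\Delta g)(\tau y)\,d\tau
\end{equation}
is smooth and radial. We define $b_j$, $\omega_j$ and $\beta_j$ by
$$
\nabla\Theta_j=-b_jy,\qquad\nabla(F*\Theta_j)=-\omega_jy,\qquad\beta_j=\sqrt{|b_j|},
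$$
so that $b_j=\sigma_j\beta_j^2$. Let $L^2_0=\Pi L^2(B_1)$. For $v\in\R^2$ let $\ell_v(y)=v_1y_2-v_2y_1$, so that $\nabla^\perp\ell_v=v$.

\begin{Lemma}\label{lem-arnold}
We have $\sigma_j\omega_j>0$ on $\R^2$. The operator $A_jg=|\omega_j|g-\beta_jF*(\beta_jg)$ is self-adjoint, Fredholm and nonnegative on $L^2_0$, and its kernel is spanned by $\beta_jy_1$ and $\beta_jy_2$.
\end{Lemma}

\begin{Lemma}\label{lem-homol}
For $q\in C_c^\infty(B_4)$ with $\overline q=0$, there are $v\in\R^2$ and $h\in C^\infty(\R^2)$ with $\overline h=0$ such that
$$
\omega_jh-F*(b_jh)+\ell_v=q .
$$
They depend linearly and continuously on $q$, and $v=0$ if $q$ is even.
\end{Lemma}

Set $W_{jk}=G_\Omega$ for $j\neq k$, and $W_{jj}=-H_\Omega$. By Lemma \ref{lem-green}, for $y,y'\in B_4$ and $l\geq0$,
\begin{equation}\label{W}
(\nabla^lW_{jk})(z_j+y,z_k+y')=O(d^{2s-2-l}).
\end{equation}
We have $V_j^0=\sum_k\gamma_k\nabla_1^\perp W_{jk}(z_j,z_k)$, where $\nabla_1$ acts on the first variable. Thus $V^0=O(d^{2s-3})=O(d^{-1})$. We split $K=K^F+K^W$, with
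$$
(K^F\vartheta)_j=\big[F*(\vartheta_j\circ\Phi_j^{-1})\big]\circ\Phi_j,\qquad
(K^W\vartheta)_j(y)=\sum_k\int W_{jk}\big(X_j(y),X_k(y')\big)\vartheta_k(y')\,dy' .
$$
We take for $\Phi_j$ the time-one map of a field $\nabla^\perp\chi_j$, with $\chi_j(Z,\cdot)$ supported in $\overline{B_{7/2}}$. If $\chi=O(d^{-k})$ with $k\geq1$, then
\begin{equation}\label{PU}
\Phi_j^{\pm1}=\id+O(d^{-k}),\qquad (P_U)_j=\ell_{U_j}+O(d^{-k})\quad\text{for fixed } U\in(\R^2)^N .
\end{equation}
We write $\cS(\chi,V)$ for the corresponding function $K\Theta-P_V$.

\begin{Lemma}\label{lem-lin}
Let $\chi,V=O(d^{-1})$ and $\chi',v=O(d^{-k})$, with $k\geq1$. Then
$$
\cS_j(\chi+\chi',V+v)=\cS_j(\chi,V)-\omega_j\dphi\chi_j'+F*(b_j\dphi\chi'_j)-\ell_{v_j}+O(d^{-k-1}).
$$
\end{Lemma}

We start from $(\chi,V)=(0,V^0)$. We expand $W_{jk}$ to second order at $(z_j,z_k)$, and use \eqref{W} and $\int y'\Theta_k(y')\,dy'=0$. The term linear in $y$ is $\ell_{V_j^0}$, which cancels with $(P_{V^0})_j$. Hence
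\begin{equation}\label{start}
\Pi\cS_j(0,V^0)=Q_j+O(d^{2s-5}),
\end{equation}
where $Q_j=O(d^{2s-4})$ is a quadratic form in $y$.

Let $r_n=3+2^{-n-1}$, and let $\zeta_n\in C_c^\infty(B_{r_n})$ be radial and equal to $1$ on $B_{r_{n+1}}$. Suppose that after $n$ corrections we have $\Pi\cS=O(d^{2s-4-n})$ on $B_{r_n}$. Lemma \ref{lem-homol}, applied to $q=\zeta_n\Pi\cS_j$, gives $h_j$ and $v_j^{(n)}$, which are $O(d^{2s-4-n})$. We set
$$
\chi_j^{(n)}=\frac{\zeta_n}{2\pi}\int_0^{2\pi}\alpha\;h_j\circ R_\alpha\,d\alpha,\qquad\text{so that}\qquad\dphi\chi_j^{(n)}=\zeta_nh_j .
$$
Since $\zeta_nb_j=b_j$, Lemma \ref{lem-lin} shows that adding $(\chi^{(n)},v^{(n)})$ to $(\chi,V)$ yields $\Pi\cS=O(d^{2s-5-n})$ on $B_{r_{n+1}}$. This defines the corrections for all $n$. As $Q_j$ is even, \eqref{start} gives the better bound $v^{(0)}=O(d^{2s-5})$.

We sum the corrections by Borel's method. Let $\xi_R$ be the convolution of the indicator function of $\{d>R\}$ with a fixed mollifier supported in the unit ball of $\R^{2N}$. It vanishes for $d<R-2$, equals $1$ for $d>R+2$, and its derivatives are bounded independently of $R$ and $\Omega$. Choose $R_n\to\infty$ so that the derivatives of order at most $n$ of $\xi_{R_n}\chi^{(n)}$ and $\xi_{R_n}v^{(n)}$ are bounded by $2^{-n}d^{2s-3-n}$. Then
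$$
\chi=\sum_{n\geq0}\xi_{R_n}\chi^{(n)},\qquad V=V^0+\sum_{n\geq0}\xi_{R_n}v^{(n)}
$$
differ by $O(d^{2s-4-n})$ from the pair obtained after $n$ corrections. By Lemma \ref{lem-lin}, $\Pi\cS(\chi,V)=O(d^{2s-4-n})$ on $B_3$ for every $n$. Moreover $\chi=O(d^{2s-4})$ and $V-V^0=O(d^{2s-5})$. This proves Theorem \ref{thm-family}.

\subsection{Proof of Lemma \ref{lem-arnold}}

We drop the index $j$ and assume $\sigma=1$. For $l\neq0$, convolution with $F$ maps $g(r)e^{il\phi}$ to $e^{il\phi}\int_0^\infty F_{|l|}(r,r')g(r')r'\,dr'$. Writing $F$ as an integral of heat kernels, we find
$$
F_l(r,r')=\frac1{2\Gamma(s)}\int_0^\infty e^{-(r^2+r'^2)/(4\tau)}\,I_l\Big(\frac{rr'}{2\tau}\Big)\tau^{s-2}\,d\tau ,
$$
where $I_l$ is the modified Bessel function. Since $0<I_l<I_1$ on $(0,\infty)$ for $l\geq2$, see \cite[\S10.37]{NIST}, we have $0<F_l<F_1$ for $l\geq2$ and $r\neq r'$. Differentiating $F*\Theta$ gives $F*(by_i)=\omega y_i$, that is,
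\begin{equation}\label{ground}
\omega(r)\,r=\int_0^1F_1(r,r')\,b(r')\,r'^2\,dr' .
\end{equation}
Thus $\omega(r)>0$ for $r>0$. Moreover, integrating by parts,
$$
\omega(0)=\int F\,\partial_1(by_1)\,dy=(2-2s)c_s\int|y|^{2s-4}y_1^2\,b\,dy>0 .
$$
Hence multiplication by $\omega$ is invertible on $L^2_0$. The operator $g\mapsto\beta F*(\beta g)$ is compact and symmetric, so $A$ is self-adjoint and Fredholm.

As $A$ commutes with rotations, we may consider each angular mode $g(r)e^{il\phi}$ separately. Let a prime denote evaluation at $r'$. For $|l|=1$, by \eqref{ground}, the quadratic form of $A$ equals
$$
\pi\iint F_1\,\big|g\beta'r'-g'\beta r\big|^2\,dr\,dr' ,
$$
which vanishes exactly when $g$ is a multiple of $\beta r$. For $|l|\geq2$ it is at least
$$
\pi\iint F_1\,\big(|g|\beta'r'-|g'|\beta r\big)^2\,dr\,dr'+2\pi\iint(F_1-F_{|l|})\,\beta\beta'|g||g'|\,rr'\,dr\,dr' .
$$
The first term vanishes only if $|g|=c\beta r$, and then the second one vanishes only if $c=0$.

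\subsection{Proof of Lemma \ref{lem-homol}}

Changing the sign of $h$ if necessary, we assume $\sigma=1$. Since $\int by_iy_k=\gamma\delta_{ik}$, there is a unique $v$ such that $\int b(q-\ell_v)y_i=0$ for $i=1,2$, and $v=0$ if $q$ is even. By Lemma \ref{lem-arnold}, there is a unique $g\in L_0^2$ orthogonal to $\ker A$ with $Ag=\beta(q-\ell_v)$. We set
$$
h=\frac{q-\ell_v+F*(\beta g)}{\omega}.
$$
Then $\overline h=0$ and $\beta h=g$ in $B_1$. Thus $\beta g=bh$, and $h$ solves the equation. Now $b$ is smooth, and convolution with $F$ maps compactly supported elements of $H^r$ to $H^{r+2s}_{\rm loc}$. By induction $h\in H^r_{\rm loc}$ for all $r$, with bounds in terms of the Sobolev norms of $q$.

\subsection{Proof of Lemma \ref{lem-lin}}

We put a tilde on the objects associated with $\chi+\chi'$. By Gronwall's lemma, the flows of $\nabla^\perp(\chi+\chi')$ and $\nabla^\perp\chi$ differ by $O(d^{-k})$ for times in $[-1,1]$. Inserting this in their integral equations gives
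$$
\widetilde\Phi^{\pm1}-\Phi^{\pm1}=\pm\nabla^\perp\chi'+O(d^{-k-1}).
$$
Since $-\{\chi',\Theta\}=b\dphi\chi'$, it follows that $\Theta\circ\widetilde\Phi^{-1}-\Theta\circ\Phi^{-1}=b\dphi\chi'+O(d^{-k-1})$, with support in $B_4$. Therefore
$$
\widetilde K^F\Theta-K^F\Theta=F*(b\dphi\chi')+\{\chi',F*\Theta\}+O(d^{-k-1}),
$$
and $\{\chi',F*\Theta\}=-\omega\dphi\chi'$. By \eqref{W}, $\widetilde K^W\Theta-K^W\Theta=O(d^{2s-3-k})=O(d^{-k-1})$. Finally $\widetilde P_a-P_a=O(d^{-k})$ and $V+v=O(d^{-1})$. Together with \eqref{PU}, this gives $(\widetilde P_{V+v}-P_V)_j=\ell_{v_j}+O(d^{-k-1})$.

\section{Proof of Theorem \ref{thm-stab}}\label{sec3}

In Section \ref{sec31} we reduce the theorem to three a priori estimates, which are proved in the remaining subsections. None of the arguments depends on the direction of time.

\subsection{Scheme of the proof}\label{sec31}

We write $\cS=\overline\cS+\rho$ and $\{\overline\cS,\cdot\}=\varpi\dphi$. Since $\nabla_y(\cS-F*\Theta)=O(d^{-1})$, formula \eqref{radial} gives $\varpi=\omega+O(d^{-1})$. We take $D_{m,n}$ so large that, on $\{d\geq D\}\times B_3$, the derivatives of $\rho$ of order at most $m+1$ are bounded by $D^{-n}\leq\eta$.

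Let $\theta$ be the maximal smooth solution given by Lemma \ref{lem-local}, and set $f_j=\theta\circ X_j(Z,\cdot)-\Theta_j$ on $B_4$. We determine $Z(t)$ by $Z(0)=Z_0$ and
\begin{equation}\label{mod}
\langle f(t),P_a(Z(t))\rangle=\langle f_0,P_a(Z_0)\rangle,\qquad1\leq a\leq2N .
\end{equation}
The right-hand side is bounded by $C\eta$. By \eqref{defP}, the Jacobian matrix of the left-hand side with respect to $Z$ is
$$
\Gamma_{aa'}=\langle\{P_{a'},\Theta+f\},P_a\rangle+\langle f,\partial_{a'}P_a\rangle .
$$
By \eqref{PU}, up to an error $C(d^{-1}+\|f\|_{H^1})$, this is the matrix of the bilinear form
$$
(U,U')\mapsto\sum_j\int(U_j'\cdot\nabla\Theta_j)\,\ell_{U_j}=-\sum_j\gamma_j\,\ell_{U_j}(U_j'),
$$
which is nondegenerate. Hence $\Gamma^{-1}$ is bounded, and the implicit function theorem defines $Z(t)$, as long as $d$ is large and $f$ is small and supported in $B_3$.

Set $u=\dot Z-V(Z)$. By \eqref{chart-eq},
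\begin{equation}\label{eqf}
\partial_tf+\varpi\dphi f+\{Kf+\rho-P_u,\Theta+f\}=0 ,
\end{equation}
or equivalently
\begin{equation}\label{eqf2}
\partial_tf+\varpi\dphi f=b\dphi(Kf+\rho-P_u)+\cQ,\qquad\cQ=-\{Kf+\rho-P_u,f\}.
\end{equation}
We call $T'\in[0,T]$ \emph{admissible} if $\theta$ and $Z$ exist on $[0,T']$, with $\theta=\cX_Z(\Theta+f)$ and
\begin{equation}\label{boot}
d(Z)\geq D,\qquad\|f\|_{H^m}\leq\sqrt\eta,\qquad\supp f\subset\overline{B_{5/2}} .
\end{equation}
In this section $A\lesssim B$ means $A\leq T^CB$, where $C$ depends only on $m$, $s$, $N$ and the profiles, and not on $p$ or $n$. Since $T\geq2$, this absorbs constant factors. The exponent $p$ is chosen last, larger than the finitely many exponents $C$ which occur. As $\eta\leq T^{-3p}$, any quantity $\lesssim\sqrt\eta$ may be assumed to be as small as we need.

The following estimates hold on $[0,T']$ for every admissible $T'$.

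\begin{Lemma}\label{lem-mod}
We have $|u|+\|\cQ\|_{H^1}\lesssim\eta$.
\end{Lemma}

\begin{Lemma}\label{lem-weak}
We have $\|f\|_{H^{-1}}\lesssim\eta$.
\end{Lemma}

\begin{Lemma}\label{lem-strong}
We have $\|f\|_{H^m}\lesssim\eta$.
\end{Lemma}

Let us conclude from these. The function $\Theta+f$ is transported by $\nabla^\perp(\overline\cS+Kf+\rho-P_u)$, whose radial component on $B_3$ is $\lesssim\eta$. Hence \eqref{stab} holds on $[0,T']$ if $p$ is large enough.

On admissible intervals $\dot Z$ and $\|\theta\|_{H^m}$ are bounded, and $\supp\theta$ stays in a fixed compact subset of $\Omega$. By Lemma \ref{lem-local}, there is a largest admissible time $T'$. Since $T^p\eta\leq\eta^{2/3}<\min(\sqrt\eta,1/2)$, the bounds \eqref{stab} improve strictly on the last two conditions in \eqref{boot}. If $T'<T$ and $d(Z(T'))>D$, slightly larger times would therefore be admissible. This proves Theorem \ref{thm-stab}.

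\subsection{Proof of Lemma \ref{lem-mod}}

We first differentiate $\cS$ in $Z$. By \eqref{defP}, the derivative $\partial_a(\cX_Z\Theta)$ is $\cX_Z(-\{P_a,\Theta\})=\cX_Z(b\dphi P_a)$, and so
$$
\partial_a(K\Theta)=\{P_a,K\Theta\}+K(b\dphi P_a).
$$
Differentiating \eqref{defP} once more and using the Jacobi identity, we see that $\partial_aP_{a'}-\partial_{a'}P_a-\{P_a,P_{a'}\}$ does not depend on $y$. Consequently
\begin{equation}\label{dS}
V\cdot\nabla_ZP_a+\{\cS,P_a\}-K(b\dphi P_a)=k_a-\partial_a\cS-P_{\partial_aV},
\end{equation}
where $k_a$ is an $N$-tuple independent of $y$. It is bounded, because all the other terms are.

We now differentiate \eqref{mod} in time, using $\partial_tf=-\{\cS+Kf-P_u,\Theta+f\}$. The terms containing $u$ add up to $\sum_{a'}\Gamma_{aa'}u_{a'}$. After an integration by parts, the remaining terms linear in $f$ are the product of $f$ with the left-hand side of \eqref{dS}. Thus
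$$
\sum_{a'}\Gamma_{aa'}u_{a'}=\langle f,\partial_a\cS-k_a+P_{\partial_aV}\rangle+\langle\{\rho,\Theta\}+\{Kf,f\},P_a\rangle .
$$
The function $\partial_a\cS-k_a$ is radial up to $\partial_a\rho$, and $|\langle f,P_{\partial_aV}\rangle|\leq C\eta$ by \eqref{mod}. Also $\|Kf\|_{H^m(B_4)}\leq C\|f\|_{H^m}\leq C\sqrt\eta$. Therefore
\begin{equation}\label{u}
|u|\leq C\big(\|\overline f\|_{L^2}+\eta\big).
\end{equation}
In particular $|u|\leq C\sqrt\eta$, and hence $\|\cQ\|_{H^1}\leq C\eta$. Averaging \eqref{eqf2} over rotations gives $\partial_t\overline f=\overline\cQ$. Thus $\|\overline f\|_{L^2}\leq CT\eta$, and \eqref{u} gives the result.

\subsection{An adiabatic invariant}

We set $\widehat Kf=Kf-\sum_a\langle f,P_a\rangle P_a$, and we consider on $(L^2_0)^N$ the operators
$$
\cB(Z)g=\sigma\varpi g-\Pi\big(\beta\widehat K(\beta g)\big),\qquad\Lambda=|\dphi|,\qquad J=\sigma\dphi\Lambda^{-1}.
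$$
Here $\cB$ is bounded and symmetric, $\Lambda\geq1$, $J^2=-I$ and $J^*=-J$. Norms without a subscript are $L^2$ norms, or operator norms on this space.

\begin{Lemma}\label{lem-adiab}
For every $n\geq1$ there is $D_n$ with the following property. Let $Z:[0,T']\to\{d\geq D_n\}$ be a smooth curve with $\int_0^{T'}\big(d(Z)^{-n}+|\dot Z-V(Z)|\big)\,dt\leq1$. Let $g$ be of class $C^1$ in time with values in the domain of every power of $\Lambda$, and assume that
$$
\partial_tg+\sigma\dphi\cB(Z(t))g=q,\qquad g(0)=0 .
$$
Then $\|\Lambda^{-1/2}g(t)\|\leq12\int_0^t\|q(t')\|\,dt'$.
\end{Lemma}

\begin{proof}
Let $\Op^\mu_k$ be the class of operator-valued functions $E(Z)$, defined for large $d$, such that
$$
\|\Lambda^r(\partial_Z^\nu E)\Lambda^{-r-\mu}\|\leq C_{r,\nu}\,d^{-k}\qquad\text{for all $r\in\R$ and all multi-indices $\nu$},
$$
with constants independent of $\Omega$. Let $\Op_k^{-\infty}=\bigcap_\mu\Op_k^\mu$. These classes are stable under adjoints, and both indices add under composition.

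\medskip
\underline{Step 1}: the structure of $\cB$. Let $\cB_0$ be the block diagonal operator with blocks
$$
g\mapsto A_jg+\sum_{i=1,2}\beta_jy_i\int\beta_jy_i\,g .
$$
It is independent of $Z$ and commutes with $\Lambda$ and $J$. By Lemma \ref{lem-arnold}, $\cB_0\geq c>0$. We claim that
\begin{equation}\label{claimB}
\cB-\cB_0\in\Op_1^0,\qquad[J,\cB]\in\Op_1^{-\infty}.
\end{equation}
Multiplication by $\beta$ commutes with $\Pi$, $\Lambda$ and $J$. So does multiplication by $\sigma(\varpi-\omega)=O(d^{-1})$. Since $\Pi$ annihilates constants, \eqref{W} shows that $\Pi K^W$ has a smooth kernel which is $O(d^{-1})$. By \eqref{PU}, the same is true, apart from the factors $\beta$, of the difference between the finite rank parts of $\cB$ and $\cB_0$. These two contributions belong to $\Op_1^{-\infty}$.

The remaining contribution is block diagonal. Apart from the factors $\beta$ and $\Pi$, its blocks are the operators $E$ with kernel $e(y,y')=F(\Phi_j(y)-\Phi_j(y'))-F(y-y')$. By the mean value formula,
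$$
\Phi_j(R_\alpha y)-\Phi_j(R_\alpha y')=R_\alpha(I+\mathsf M)(y-y'),
$$
where the matrix $\mathsf M(Z,\alpha,y,y')$ and all its derivatives are bounded by $Cd^{-1}$. As $F$ is radial and homogeneous, we obtain for large $d$
$$
\big|\partial_\alpha^k\partial_Z^\nu\big(e(R_\alpha y,R_\alpha y')\big)\big|\leq C_{k,\nu}\,d^{-1}|y-y'|^{2s-2}.
$$
Let $\Pi_l$ be the projection on the angular mode $l$. Rotating both variables of the kernel multiplies $\Pi_lE\Pi_{l'}$ by $e^{i(l-l')\alpha}$. By Schur's test, it follows that
$$
\|\Pi_l(\partial_Z^\nu E)\Pi_{l'}\|\leq C_{k,\nu}\,d^{-1}(1+|l-l'|)^{-k}\qquad\text{for all }k.
$$
Hence $\Pi E\Pi\in\Op_1^0$. Its commutator with $J$ involves only the entries with $ll'<0$, for which $|l-l'|=|l|+|l'|$. This commutator is therefore in $\Op_1^{-\infty}$, and \eqref{claimB} is proved.

\medskip
\underline{Step 2}: the normal form. The function $w=\Lambda^{-1/2}g$ satisfies
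$$
\partial_tw=L_1w+\Lambda^{-1/2}q,\qquad L_1=-J\Lambda^{1/2}\cB\Lambda^{1/2}.
$$
Let $\mathsf A=\Lambda\cB_0$, which is self-adjoint with $\mathsf A\geq c$, and let $L_0=-J\mathsf A$. We construct $L_k$, $k\geq1$, such that
\begin{equation}\label{ind}
JL_k\text{ is symmetric},\qquad L_k-L_0\in\Op_1^1,\qquad\Sigma_k:=\tfrac12(L_k+L_k^*)\in\Op_k^{-\infty}.
\end{equation}
For $k=1$ this follows from \eqref{claimB}. Assume \eqref{ind}, and write $L_k=-JE$ with $E$ symmetric. Then $\Sigma_k=\frac12(EJ-JE)$, so that $J\Sigma_k$ is symmetric and anticommutes with $J$. The operator
$$
Y_k=-\int_0^\infty e^{-\tau\mathsf A}\,J\Sigma_k\,e^{-\tau\mathsf A}\,d\tau
$$
has the same two properties and belongs to $\Op_k^{-\infty}$, because $e^{-\tau\mathsf A}$ commutes with $J$ and $\Lambda$ and has norm at most $e^{-c\tau}$. It satisfies $\mathsf AY_k+Y_k\mathsf A=-J\Sigma_k$, whence
$$
[L_0,Y_k]=-J(\mathsf AY_k+Y_k\mathsf A)=-\Sigma_k .
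$$
We define
$$
L_{k+1}=e^{-Y_k}L_ke^{Y_k}-e^{-Y_k}\,V\cdot\nabla_Z(e^{Y_k}).
$$
Since $e^{\pm Y_k}-I\mp Y_k\in\Op_{2k}^{-\infty}$ and $V=O(d^{-1})$, we have $L_{k+1}-(L_k-\Sigma_k)\in\Op_{k+1}^{-\infty}$. This gives the last two properties in \eqref{ind} for $k+1$. Next, $Je^{-Y_k}=e^{Y_k}J$, so that
$$
JL_{k+1}=e^{Y_k}(JL_k)e^{Y_k}-e^{Y_k}J\,V\cdot\nabla_Z(e^{Y_k}).
$$
The first term is symmetric. So is the second, as one sees by differentiating $e^{Y_k}Je^{Y_k}=J$. This completes the induction.

\medskip
\underline{Step 3}: conclusion. Let $\mathsf U=e^{Y_1}\cdots e^{Y_n}$, $\widetilde w=\mathsf U^{-1}w$ and $u=\dot Z-V(Z)$. Then
$$
\partial_t\widetilde w=L_{n+1}\widetilde w-\mathsf U^{-1}(u\cdot\nabla_Z\mathsf U)\widetilde w+\mathsf U^{-1}\Lambda^{-1/2}q .
$$
If $D_n$ is large, then $\|\mathsf U^{\pm1}\|\leq2$, $\|\mathsf U^{-1}u\cdot\nabla_Z\mathsf U\|\leq|u|$ and $\|\Sigma_{n+1}\|\leq d^{-n}$. Therefore
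$$
\frac12\frac d{dt}\|\widetilde w\|^2\leq\big(d^{-n}+|u|\big)\|\widetilde w\|^2+2\|q\|\,\|\widetilde w\|,
$$
and Gronwall's lemma gives $\|w(t)\|\leq4e\int_0^t\|q\|$.
\end{proof}

\subsection{Proof of Lemma \ref{lem-weak}}

Let $\zeta\in C_c^\infty(B_4)$ be radial and equal to $1$ on $B_3$. We introduce the twist maps
$$
\cT_j(t,y)=R_{\alpha_j(t,y)}\,y,\qquad\alpha_j(t,y)=\zeta(y)\int_0^t\varpi_j(Z(t'),y)\,dt' .
$$
They preserve areas and circles, and on $B_3$ they are the flow of $\varpi_j\dphi$. The derivatives of order $k$ of $\cT_j^{\pm1}$ are bounded on $B_4$ by $C_kT^k$. By duality and interpolation,
\begin{equation}\label{twist}
\|h\circ\cT^{\pm1}\|_{H^k}\lesssim\|h\|_{H^k}\qquad\text{for all real } |k|\leq m .
\end{equation}
We rewrite \eqref{eqf2} as
$$
\partial_tf+\varpi\dphi f=b\dphi\widehat Kf+\mathcal E,\qquad\mathcal E=\cQ+b\dphi\Big(\rho-P_u+\sum_a\langle f,P_a\rangle P_a\Big).
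$$
By \eqref{mod} and Lemma \ref{lem-mod}, $\|\mathcal E\|_{H^1}\lesssim\eta$. We define $f^\sharp$ and $g$ by
\begin{align*}
\partial_tf^\sharp+\varpi\dphi f^\sharp&=\mathcal E,& f^\sharp(0)&=f_0,\\
\partial_tg+\varpi\dphi g&=\sigma\beta\dphi\widehat Kf,& g(0)&=0 .
\end{align*}
Since $\beta$ is radial and $b=\sigma\beta^2$, we have $f=f^\sharp+\beta g$. The function $f^\sharp$ is supported in $\overline{B_{5/2}}$, and $\|f^\sharp\|_{H^1}\lesssim\eta$ by Duhamel's formula and \eqref{twist}. The function $g$ is the product of $\beta$ and a smooth function with zero angular mean. Substituting $f=f^\sharp+\beta g$ in its equation, we get
$$
\partial_tg+\sigma\dphi\cB g=\sigma\beta\dphi\widehat Kf^\sharp .
$$
The $L^2$ norm of the right-hand side is at most $C\|f^\sharp\|_{H^1}\lesssim\eta$. Moreover $\int_0^{T'}(d^{-n}+|u|)\,dt\lesssim\eta$, so this integral is at most $1$. With $D_{m,n}\geq D_n$, Lemma \ref{lem-adiab} gives $\|\Lambda^{-1/2}g\|\lesssim\eta$. Finally, for $\varphi\in H^1(\R^2)^N$,
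$$
|\langle\beta g,\varphi\rangle|=|\langle\Lambda^{-1}g,\beta\Lambda\Pi\varphi\rangle|\leq C\|\Lambda^{-1/2}g\|\,\|\varphi\|_{H^1}.
$$
Hence $\|f\|_{H^{-1}}\lesssim\eta$.

\subsection{Proof of Lemma \ref{lem-strong}}

We fix $j$ and set $h=f_j\circ\cT_j$ and $\Xi=\Phi_j\circ\cT_j$. With the operator $F_\Xi$ defined in \eqref{FXi}, equation \eqref{eqf} becomes
$$
\partial_th+\{F_\Xi h+q,\Theta_j+h\}=0,\qquad q=(K^Wf+\rho-P_u)_j\circ\cT_j .
$$
The kernel of $K^W$ is smooth, so Lemmas \ref{lem-mod} and \ref{lem-weak} give $\|q\|_{C^{m+1}(B_3)}\lesssim\eta$. By \eqref{boot}, \eqref{twist} and Lemma \ref{lem-weak},
$$
\|h\|_{H^m}\lesssim\sqrt\eta,\qquad\|h\|_{H^{-1}}\lesssim\eta .
$$
We apply $\partial^\alpha$ to the equation, multiply by $\partial^\alpha h$, integrate, and sum over $|\alpha|\leq m$. As $\int\partial^\alpha h\,\{q,\partial^\alpha h\}=0$, the contribution of $q$ is $\lesssim\eta\|h\|_{H^m}$. The other term is estimated by Lemma \ref{lem-energy}. We obtain
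$$
\frac d{dt}\|h\|_{H^m}^2\lesssim\big(\|h\|_{H^{m-2s}}+\eta\big)\|h\|_{H^m}.
$$
For every $R\geq1$ we have $\|h\|_{H^{m-2s}}\leq CR^{-2s}\|h\|_{H^m}+CR^{m+1}\|h\|_{H^{-1}}$. Taking for $R$ a large enough fixed power of $T$, we arrive at
$$
\frac d{dt}\|h\|^2_{H^m}\leq\frac1T\|h\|_{H^m}^2+T^C\eta^2 .
$$
Gronwall's lemma on $[0,T']\subset[0,T]$ gives $\|h\|_{H^m}\lesssim\eta$, and we conclude by \eqref{twist}.

\section{Proof of Theorem \ref{thm-main} and of Corollary \ref{cor}}\label{sec4}

\subsection{Proof of Theorem \ref{thm-main}}

Let $\Omega_\eps=\eps^{-1}\Omega$. Then $G_\Omega(\eps x,\eps y)=\eps^{2s-2}G_{\Omega_\eps}(x,y)$. Hence, if $\theta$ solves \eqref{gsqg} in $\Omega_\eps$, then $\eps^{-2}\theta(\eps^{2s-4}t,x/\eps)$ solves it in $\Omega$. In passing from $\Omega_\eps$ to $\Omega$, both $\dot Z$ and $V^0$ are multiplied by $\eps^{2s-3}$, and $\cH$ by $\eps^{2s-2}$. We take for $\theta_0^\eps$ the rescaling of the function $\cX_{Z_0/\eps}\Theta$ on $\Omega_\eps$, and from now on we work in $\Omega_\eps$.

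We apply Theorem \ref{thm-stab} with
$$
f_0=0,\qquad r=1,\qquad D=\delta/\eps,\qquad T=\eps^{-M-4+2s},\qquad\eta=T^{-3p},\qquad n>3p(M+4).
$$
Its hypotheses hold for small $\eps$, and $T^p\eta\leq T^{-2}\leq\eps^6$. By Theorem \ref{thm-family}, the functions $\theta_j=(\Theta_j+f_j)\circ\Phi_j^{-1}$ satisfy \eqref{shape}, and $|\dot Z-V^0(Z)|\leq C\eps^{5-2s}$.

The energy $\frac12\int\psi\theta$ is conserved, since $\int\psi\{\psi,\theta\}=0$. Replacing $\theta_j$ by $\Theta_j$ changes it by at most $C\eps^{4-2s}$. We then expand $W_{jk}$ at $(z_j,z_k)$. The first order terms integrate to zero, so \eqref{W} gives
$$
\Big|\frac12\int\psi\theta-\frac12\sum_j\int\Theta_j\,F*\Theta_j-\cH(Z)\Big|\leq C\eps^{4-2s}.
$$
Thus $\cH(Z(t))$ varies by at most $C\eps^{4-2s}$. Returning to $\Omega$, we obtain \eqref{motion} and the final alternative, with $T_\eps=\eps^{4-2s}T'$.

\subsection{Proof of Corollary \ref{cor}}

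For (i), take $\delta<\frac12\min_{[0,T]}d(Z^0)$. The field $V^0$ is Lipschitz near the trajectory $Z^0$. By \eqref{motion} and Gronwall's lemma, $|Z-Z^0|\leq C\eps^2$ on $[0,\min(T,T_\eps)]$. Hence $d(Z)>\delta$ on this interval, and $T_\eps\geq T$.

In case (ii) we have $\cH\geq c\,d^{2s-2}$. In case (iii), Lemma \ref{lem-green} gives $-\cH\geq c\,d^{2s-2}$. In both cases we choose $\delta$ with $c\,\delta^{2s-2}>|\cH(Z_0)|+1$, and then \eqref{motion} excludes $d(Z(T_\eps))=\delta$.

For (iv), we may assume that $r$ and $\delta$ are so small that $d>\delta$ on $\{|Z-Z_*|\leq r\}$, and that $|\cH-\cH(Z_*)|\geq2c>0$ on the boundary of this ball. We choose $r'<r$ such that $|\cH(Z_0)-\cH(Z_*)|<c$ for $|Z_0-Z_*|<r'$. By \eqref{motion}, the curve $Z$ cannot reach the boundary of the ball when $\eps$ is small.

\section{Proof of Theorem \ref{thm-global}}\label{sec5}

We first correct $Z^0$ into a trajectory of $V$. We then solve \eqref{gsqg} backward from later and later times.

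\subsection{A trajectory of the corrected system}

We look for a solution of $\dot Z=V(Z)$ of the form $Z^*(t)=t^\lambda(\widehat Z+\xi(\tau))$, with $\tau=\log t$. Since $\kappa(2s-3)=\kappa-1$, we have $V^0(t^\lambda Y)=t^{\lambda-1}V^0(Y)$, and $V^0(\widehat Z)=\lambda\widehat Z$. The equation becomes
$$
\xi'=V^0(\widehat Z+\xi)-\lambda(\widehat Z+\xi)+t^{1-\lambda}(V-V^0)\big(t^\lambda(\widehat Z+\xi)\big)=:\mathsf L\xi+\mathsf r(\tau,\xi),
$$
where $\mathsf L=\nabla V^0(\widehat Z)-\lambda$ is a real linear map. As $V-V^0=O(d^{2s-5})$, for small $\xi$ and large $\tau$ we have
$$
|\mathsf r(\tau,0)|\leq Ce^{-2\kappa\tau},\qquad|\nabla_\xi\mathsf r(\tau,\xi)|\leq C\big(|\xi|+e^{-\kappa\tau}\big).
$$
Choose $\mu\in(3\kappa/2,2\kappa)$ such that $\mathsf L+\mu$ has no eigenvalue on the imaginary axis. Integrating its stable components from $\tau_0$ and its unstable components from $+\infty$ gives a right inverse of $\frac d{d\tau}-\mathsf L$ which is bounded, uniformly in $\tau_0$, for the norm $\sup_{\tau\geq\tau_0}e^{\mu\tau}|\xi(\tau)|$. For large $\tau_0$, the contraction principle yields a solution in the unit ball. Thus, for large $t$,
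\begin{equation}\label{Zstar}
\dot Z^*=V(Z^*),\qquad|Z^*(t)-Z^0(t)|\leq t^{-\kappa/2}.
\end{equation}
Since $|\nabla V|\leq Cd^{2s-4}$, there are $c,C_0>0$ such that, for large $t$,
\begin{equation}\label{lip}
d(Z)\geq c\,t^\kappa\quad\text{and}\quad|\nabla V(Z)|\leq C_0/t\qquad\text{whenever }|Z-Z^*(t)|\leq1 .
\end{equation}

\subsection{Solving backward}

Let $t_0$ be large and set $t_k=t_0^{2^k}$. For $l\geq1$, let $\theta^l$ be the solution of \eqref{gsqg} with $\theta^l(t_l)=\cX_{Z^*(t_l)}\Theta$. Fix $m\geq5$, let $p$ be given by Theorem \ref{thm-stab}, and set $q=6(p+C_0+3)$. We claim that there is $t(m)$, independent of $l$, such that for $k<l$ and $t_k\geq t(m)$ the solution $\theta^l$ exists on $[t_k,t_{k+1}]$ and equals $\cX_Z(\Theta+f)$ there, with
\begin{equation}\label{back}
\|f\|_{H^m}+|Z-Z^*|\leq t_k^{-q/2},\qquad\supp f\subset\overline{B_{r_k}},\qquad r_k=1+\sum_{i\geq k}t_i^{-1}.
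\end{equation}

We argue by descending induction on $k$. At time $t_{k+1}$ we have $\|f\|_{H^m}+|Z-Z^*|\leq t_{k+1}^{-q/2}=t_k^{-q}$ and $\supp f\subset\overline{B_{r_{k+1}}}$. We apply Theorem \ref{thm-stab} backward from $t_{k+1}$, with
$$
T=t_k^2,\qquad\eta=t_k^{-q},\qquad D=t_k^{\kappa/2},\qquad r=r_{k+1},
$$
and a fixed integer $n\geq2q/\kappa$. Its hypotheses hold when $t_k$ is large. As long as $t\geq t_k$ and $d(Z)>D$, it gives $\|f\|_{H^m}+|\dot Z-V(Z)|\leq t_k^{2p-q}\leq t_k^{-1}$ and $\supp f\subset\overline{B_{r_k}}$. As long as moreover $|Z-Z^*|\leq1$, Gronwall's lemma and \eqref{lip} give
$$
|Z-Z^*|\leq\Big(\frac{t_{k+1}}{t_k}\Big)^{C_0}\big(t_k^{-q}+t_k^{2+2p-q}\big)\leq2\,t_k^{C_0+2+2p-q}.
$$
By the choice of $q$, these bounds imply \eqref{back}. In particular $|Z-Z^*|<1$, and $d(Z)\geq ct_k^\kappa>D$ by \eqref{lip}. The solution therefore reaches the time $t_k$, and the claim is proved.

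We now fix $t_0\geq t(5)$ large. Then $\theta^l$ is smooth on $[t_0,t_l]$. By \eqref{back}, \eqref{Zstar} and Theorem \ref{thm-family}, it has the form $\sum_j\theta_j^l(t,\cdot-z_j^0(t))$, with $\supp\theta^l_j\subset B_2$ and
\begin{equation}\label{final}
\|\theta_j^l(t)-\Theta_j\|_{H^m}\leq C_mt^{-\kappa/2}
\end{equation}
for $m=5$ and $t_0\leq t\leq t_l$. For $m>5$, the claim gives \eqref{final} on $[t_k,t_l]$, where $k$ is the first index with $t_k\geq t(m)$. Lemma \ref{lem-local} extends this bound to the fixed interval $[t_0,t_k]$, uniformly in $l>k$. The equation then bounds all time derivatives on compact intervals. By the Arzel\`a--Ascoli theorem, a subsequence of $\theta^l$ converges in $C^\infty_{\rm loc}([t_0,\infty)\times\R^2)$, and its limit has the required properties.

\section{Appendix}

We gather here three auxiliary results. The first concerns the regular part of the Green function.

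\begin{Lemma}\label{lem-green}
Let $\delta_\Omega=\dist(\cdot,\R^2\setminus\Omega)$. The function $H_\Omega$ is symmetric and smooth on $\Omega\times\Omega$, and
$$
|\partial_x^\alpha\partial_y^{\alpha'}H_\Omega(x,y)|\leq C_{\alpha,\alpha'}\,\delta_\Omega(x)^{-|\alpha|}\,\delta_\Omega(y)^{2s-2-|\alpha'|},
$$
with constants independent of $\Omega$. If $\Omega$ is bounded and Lipschitz, then $\cR_\Omega\geq c\,\delta_\Omega^{2s-2}$ for some $c=c(\Omega,s)>0$.
\end{Lemma}

\begin{proof}
We use classical facts on the $s$-harmonic measure $\mu_x$, see \cite{Landkof,Bogdan}. It is a measure of mass at most one on $\R^2\setminus\Omega$. For bounded $\varphi$, the function $x\mapsto\int\varphi\,d\mu_x$ is $s$-harmonic in $\Omega$. Finally $H_\Omega(x,y)=\int F(w-y)\,d\mu_x(w)$, and this function is symmetric.

It follows that, for $y\in\Omega$, the function $\partial_y^{\alpha'}H_\Omega(\cdot,y)$ is $s$-harmonic in $\Omega$ and bounded on $\R^2$ by $C\delta_\Omega(y)^{2s-2-|\alpha'|}$. Differentiating the Poisson formula of the disc of center $x$ and radius $\delta_\Omega(x)/2$ gives the estimate.

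For the last assertion let $r=\delta_\Omega(x)$. On $\R^2\setminus\Omega$, the measure $\mu_x$ dominates the $s$-harmonic measure of $x+B_r$, whose density is at least $cr^{-2}$ on $\{r<|w-x|<2r\}$. If $\Omega$ is bounded and Lipschitz, its complement meets this annulus in a set of area at least $cr^2$.
\end{proof}

Let $F_0$ be the operator of convolution with $\zeta F$, where $\zeta\in C_c^\infty(\R^2)$ is radial and equal to $1$ on $B_8$. If $h$ is supported in $B_4$, then $F_0h=F*h$ on $B_4$. The operator $F_0$ is a symmetric Fourier multiplier whose symbol is smooth and of order $-2s$. For a symbol $\mathsf p$ of order $\mu$, the mean value theorem and Peetre's inequality give
$$
\langle\xi\rangle^r|\mathsf p(\xi)-\mathsf p(\xi')|\leq C\langle\xi-\xi'\rangle^{1+|r|+|\mu-1|}\langle\xi'\rangle^{r+\mu-1},\qquad\langle\xi\rangle=(1+|\xi|^2)^{1/2}.
$$
By Young's inequality, and since $s<1$, we deduce the commutator estimates
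\begin{equation}\label{comm}
\|[F_0,a]g\|_{H^1}\leq C\|a\|_{H^6}\|g\|_{H^{-2s}},\qquad\|[\partial_iF_0,a]g\|_{L^2}\leq C\|a\|_{H^4}\|g\|_{H^{-2s}}.
\end{equation}
As $\partial_iF_0$ is skew-symmetric, $2\int ag\,\partial_iF_0g=-\int g\,[\partial_iF_0,a]g$. This is the cancellation used in \cite{CCCGW}, and it gives
\begin{equation}\label{cancel}
\Big|\int g\,\{F_0g,\vartheta\}\Big|\leq C\|\vartheta\|_{H^5}\|g\|_{L^2}\|g\|_{H^{-2s}}.
\end{equation}
For an area-preserving diffeomorphism $\Xi$ of $\R^2$ equal to the identity outside $B_4$, we set
\begin{equation}\label{FXi}
F_\Xi h=\big[F_0(h\circ\Xi^{-1})\big]\circ\Xi .
\end{equation}

\begin{Lemma}\label{lem-energy}
Let $m\geq5$ and $R\geq2$, and assume that $\|\Xi^{\pm1}\|_{C^{m+6}(B_4)}\leq R$. Then, for $h\in C_c^\infty(B_3)$ and $|\alpha|\leq m$,
$$
\Big|\int\partial^\alpha h\;\partial^\alpha\{F_\Xi h,\Theta_j+h\}\Big|\leq R^C\big(\|h\|_{H^{m-2s}}+\|h\|_{H^m}^2\big)\|h\|_{H^m},
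$$
where $C$ depends only on $m$, $s$ and $\Theta_j$.
\end{Lemma}

\begin{proof}
Composition with $\Xi^{\pm1}$ preserves brackets and integrals, and has norm at most $R^C$ on $H^r$ for $|r|\leq m$. Hence $\|F_\Xi h\|_{H^m}\leq R^C\|h\|_{H^{m-2s}}$, and \eqref{cancel} holds for $F_\Xi$ with the constant $R^C$.

Conjugation by $\Xi$ turns $\partial^\alpha$ into an operator $\sum_{|\nu|\leq m}a_\nu\partial^\nu$, whose coefficients are constant outside $B_4$ and bounded in $C^6$ by $R^C$. Since $[a_\nu\partial^\nu,F_0]=[a_\nu,F_0]\partial^\nu$, the first estimate in \eqref{comm} gives
$$
\|[\partial^\alpha,F_\Xi]h\|_{H^1}\leq R^C\|h\|_{H^{m-2s}}.
$$
With $\vartheta=\Theta_j+h$, we write
$$
\partial^\alpha\{F_\Xi h,\vartheta\}=\{F_\Xi\partial^\alpha h,\vartheta\}+\{[\partial^\alpha,F_\Xi]h,\vartheta\}+\sum_{\nu<\alpha}\binom\alpha\nu\{\partial^\nu F_\Xi h,\partial^{\alpha-\nu}\vartheta\}.
$$
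By the preceding bounds, the first two terms contribute at most $R^C(1+\|h\|_{H^m})\|h\|_{H^{m-2s}}\|h\|_{H^m}$. In the sum, the part containing $\Theta_j$ is bounded in $L^2$ by $C\|F_\Xi h\|_{H^m}$. In the other part, the term $\nu=0$ is orthogonal to $\partial^\alpha h$. For $0<\nu<\alpha$, the two factors belong to $H^{m-1-|\nu|}$ and $H^{|\nu|-1}$. These exponents are nonnegative integers with sum $m-2\geq3$, so one factor is in $L^\infty$ and the other in $L^2$. Their product is bounded in $L^2$ by $R^C\|h\|_{H^m}^2$.
\end{proof}

\begin{Lemma}\label{lem-local}
Each $\theta_0\in C_c^\infty(\Omega)$ generates a unique maximal smooth solution of \eqref{gsqg}. As long as its support lies in a compact set $E\subset\Omega$,
\begin{equation}\label{tame}
\Big|\frac d{dt}\|\theta\|^2_{H^k}\Big|\leq C_{k,E}\,\|\theta\|_{H^5}\|\theta\|_{H^k}^2\qquad\text{for all }k\geq5 .
\end{equation}
The solution extends beyond any bounded time interval on which $\|\theta\|_{H^5}$ is bounded and the support stays in a compact subset of $\Omega$.
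\end{Lemma}

\begin{proof}
This is the usual local theory, as in \cite{CCCGW}. Near $E\times E$, the kernel $G_\Omega(x,y)$ is the sum of $(\zeta F)(x-y)$ and of a function in $C_c^\infty(\R^4)$. Consider the equation in $\R^2$ with this modified kernel. The smooth part contributes a harmless transport term. For the part $F_0$ we expand as in the previous proof, with $\Xi=\id$ and $\vartheta=h=\theta$. The leading term is controlled by \eqref{cancel}, and the term $\nu=0$ gives zero. By the Gagliardo--Nirenberg inequality, the other terms are bounded in $L^2$ by
$$
C\big(\|\nabla^2F_0\theta\|_{L^\infty}+\|\nabla^2\theta\|_{L^\infty}\big)\|\theta\|_{H^k}.
$$
This gives \eqref{tame}. For two solutions, \eqref{cancel} gives $\big|\frac d{dt}\|\theta-\theta'\|_{L^2}^2\big|\leq C\|\theta\|_{H^5}\|\theta-\theta'\|^2_{L^2}$, and uniqueness follows.

The estimate \eqref{tame} holds uniformly for the Friedrichs approximations. They therefore converge, along a subsequence, to a smooth solution on an interval which depends only on $E$ and $\|\theta_0\|_{H^5}$. The velocity is bounded by $C\|\theta\|_{H^5}$. On a possibly shorter interval of the same kind, the support thus stays in the region where the kernel was not modified. This gives existence and the continuation criterion.
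\end{proof}

\end{document}
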